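\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\V{\mathbb V}
\def\q{\mathfrak q}\def\g{\mathfrak g}\def\gl{\mathfrak{gl}}\def\m{\mathfrak m}
\def\UU{\mathfrak U}\def\SS{\mathfrak S}\def\JJ{\mathfrak J}
\def\M{\mathcal M}\def\tM{\widetilde{\mathcal M}}
\def\O{\mathcal O}\def\tO{\widetilde{\mathcal O}}
\def\bi{\mathbf i}\def\bj{\mathbf j}\def\bd{\mathbf d}
\def\eps{\varepsilon}\def\la{\lambda}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nat}{Nat}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\pr}{pr}
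\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Projective functors for queer Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the projective functors between arbitrary integral blocks
for the Lie superalgebra $\q_n(\C)$, and describe all natural
transformations between them, using a quotient of the super Kac-Moody
2-category of odd type B. This extends theorems of Bernstein-Gelfand
and Soergel to atypical blocks.
\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Overview.}
For a complex reductive Lie algebra, tensoring with finite-dimensional
modules is understood through two theorems.
\begin{itemize}
\item Bernstein and Gelfand \cite{BG} classified the indecomposable
summands of these functors, and showed that a projective functor is
determined by its effect on characters.
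\item Soergel \cite{So} computed the natural transformations between
them. This gives a graded description of the category of
Harish-Chandra bimodules.
\end{itemize}
Both theorems start from a projective Verma module in the source block.
For Lie superalgebras, such a module is available in typical blocks,
where one can reduce to the even part; see \cite{P,FM,MM}. We know of
no analog of either theorem when the source and target are both
atypical. In this article we prove both for the queer Lie superalgebra
$\q_n(\C)$ and all blocks with integer weights.

The role of Soergel bimodules is played by a quotient of the super
Kac-Moody 2-category of Brundan and Ellis \cite{BE}. The main idea of
that paper is that quiver Hecke relations, one adjunction and an
inversion relation already force a second adjunction, a calculus of
bubbles, and a spanning set for all 2-morphisms. We use this twice. The
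short list of defining relations is what we verify in order to get an
action. The derived relations then move any natural transformation
between projective functors into a single typical block, and bound the
number of diagrams that survive there.

\vspace{2mm}\noindent{\bf Projective functors.}
We work over $\C$. Morphisms in supercategories need not be even, and
$\Nat$ denotes supernatural transformations. We write
$\Theta\prec\Theta'$ if $\Theta$ is isomorphic to a summand of a finite
direct sum of copies of $\Theta'$ and its parity shift $\Pi\Theta'$.

Let $\q=\q_n(\C)$, with even part $\gl_n$. Let $U\supset U_0$ be their
enveloping algebras, with induction and restriction functors $\Ind$
and $\Res$. A finite-dimensional supermodule is {\em rational} if the
action of $\gl_n$ integrates to a rational action of $GL_n$. Let $\M^0$
consist of the finitely generated $U_0$-supermodules on which the
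center acts through a finite-dimensional quotient, with only central
characters $\chi$ of weights in $\Z^n$ occurring. It is the direct sum
of subcategories $\M^0_\chi$, with projections $\pr_\chi$. Let $\M$
consist of the $U$-supermodules whose restriction lies in $\M^0$. It
contains the BGG category $\O$ with weights in $\Z^n$.

For $\mu\in\Z^n$, put $\wt(\mu):=\sum_k\operatorname{sgn}(\mu_k)\eps_{|\mu_k|}$.
These elements make up the set
$P_n:=\{\gamma=\sum_{j\ge1}\gamma_j\eps_j\mid\gamma_j\in\Z,\ \sum_j|\gamma_j|\le n\}$.
They label central characters of $U$, so that
\begin{equation}\label{blocks}
\M=\bigoplus_{\gamma\in P_n}\M_\gamma;
\end{equation}
see section~\ref{trans}. We refer to the summands as blocks. As in
\cite{BD1,BD2}, it is convenient to twist by Clifford superalgebras
$C_m$. Let $m(\gamma):=2n+\sum_j\gamma_j$ and
$A_\gamma:=U\otimes C_{m(\gamma)}$. Let $\tM_\gamma$ consist of the
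$A_\gamma$-supermodules which lie in $\M_\gamma$, and define
$\tO_\gamma$ similarly. Thus $\tM_\gamma$ is equivalent to $\M_\gamma$
or to its Clifford twist, from which $\M_\gamma$ is recovered by
twisting again.

\begin{definition}\label{defproj}
A superfunctor $\Theta:\tM_\gamma\to\tM_\delta$ is a {\em translation
functor} if $\Theta\prec C_{m(\delta)}\otimes\pr_\delta(E\otimes-)$ for
a rational $\q$-supermodule $E$. It is a {\em projective functor} if
$\Theta\prec\Theta'$, where $\Theta'$ is a finite sum of functors
$$
C_{m(\delta)}\otimes\pr_\delta\Ind(E\otimes\pr_\chi\Res-)
$$
for rational $\gl_n$-modules $E$. In both formulae the Clifford action
on the argument is forgotten. Omitting the Clifford factors gives the
same notions on $\M$.
\end{definition}

We have $\Ind(E\otimes\Res X)\cong(\Ind E)\otimes X$, and the projective
rational $\q$-supermodules are the summands of the modules $\Ind E$. So
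projective functors are the pieces of the functors of tensoring with
projective modules. The restriction to projective modules is vacuous for
$\gl_n$, but it is needed here; see Example~\ref{rankone}.

\vspace{2mm}\noindent{\bf The odd Schur 2-category.}
Let $\g$ be of type $\mathrm B_\infty$, with vertices $0,1,2,\dots$, of
which only $0$ is odd. For $j>0$ we set
$$
\alpha_0=\eps_1,\quad\alpha_j=\eps_{j+1}-\eps_j,\quad
\langle h_0,\gamma\rangle=2\gamma_1,\quad
\langle h_j,\gamma\rangle=\gamma_{j+1}-\gamma_j.
$$
Let $\UU(\g)$ be the Kac-Moody 2-supercategory of
\cite[Definition 1.5]{BE}, graded using $d_0=1$ and $d_j=2$, with the
parameters supplied by Theorem~\ref{kkt} below. It has 1-morphisms
$E_j1_\gamma$ and $F_j1_\gamma$, a dot $x$ and a crossing $\tau$
satisfying the quiver Hecke superalgebra relations, and an adjunction
$\eta:1\to F_jE_j$, $\eps:E_jF_j\to1$. Let $\sigma:E_iF_j\to F_jE_i$ be
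the mate of $\tau$, and let $h:=\langle h_j,\gamma\rangle$. The {\em
inversion relations} ask that $\sigma$ is invertible for $i\neq j$, and
that the following are invertible for $i=j$:
\begin{equation}\label{inv}
\begin{aligned}
\textstyle\sigma\oplus\bigoplus_{r=0}^{h-1}\eps\circ x^rF_j&:
E_jF_j1_\gamma\to F_jE_j1_\gamma\oplus1_\gamma^{\oplus h}&&(h\ge0),\\
\textstyle\sigma\oplus\bigoplus_{r=0}^{-h-1}F_jx^r\circ\eta&:
E_jF_j1_\gamma\oplus1_\gamma^{\oplus-h}\to F_jE_j1_\gamma&&(h\le0).
\end{aligned}
\end{equation}
A {\em word} is a composite of $E_j$'s and $F_j$'s. For a sequence $\bi$
of vertices, $E_\bi$ and $F_\bi$ denote the corresponding words.

\begin{definition}
Let $\SS$ be the graded super Karoubi envelope of the quotient of
$\UU(\g)$ by the identity 2-morphisms of the $1_\gamma$ with
$\gamma\notin P_n$. A weight is {\em regular} if it equals
$-\eps_{a_1}-\dots-\eps_{a_n}$ for distinct $a_1,\dots,a_n$. Let $\JJ$
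consist of the summands of sums of shifts of words which pass through a
regular weight.
\end{definition}

\begin{theorem}\label{A}
The 2-supercategory $\SS$ acts on the supercategories $\tM_\gamma$ by
translation functors, and the action has the following properties.
\begin{enumerate}
\item[(i)] For $X,Y:\gamma\to\delta$ with $X$ in $\JJ$, it induces an
isomorphism
$$
\prod_{d\in\Z}\Hom_\SS(X,Y)_d\stackrel{\sim}{\longrightarrow}\Nat(X,Y).
$$
\item[(ii)] The projective functors are exactly the functors isomorphic
to 1-morphisms in $\JJ$. They have the Krull-Schmidt property. The
indecomposable ones, up to parity shift, are in bijection with the
indecomposable 1-morphisms in $\JJ$, up to degree and parity shift.
\end{enumerate}
\end{theorem}

\vspace{2mm}\noindent{\bf Characters.}
Let $\V$ be the natural $\g$-module over $\Q$, with basis $v_a$
$(a\in\Z)$. The Chevalley generators act as follows, where $j>0$, and
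they kill all other basis vectors:
\begin{equation}\label{nat}
\begin{aligned}
e_jv_j&=v_{j+1},&e_jv_{-j-1}&=v_{-j},&e_0v_{-1}&=2v_0,&e_0v_0&=v_1,\\
f_jv_{j+1}&=v_j,&f_jv_{-j}&=v_{-j-1},&f_0v_1&=2v_0,&f_0v_0&=v_{-1}.
\end{aligned}
\end{equation}
We identify the character of the Verma supermodule $M(\mu)\in\tO$ with
$v_\mu:=v_{\mu_1}\otimes\dots\otimes v_{\mu_n}$. A translation functor
$\Theta$ then defines an operator $[\Theta]$ on $\V^{\otimes n}$. Using
the invariant form on $\V$, we view operators with finitely many
non-zero matrix entries as elements of
$\V^{\otimes n}\otimes\V^{\otimes n}$. Let $T\subset\V^{\otimes n}$ be
the space of traceless tensors. Let $\V_r$ be the span of the $v_a$ with
$|a|\le r$, and $T_r:=T\cap\V_r^{\otimes n}$. These are modules over the
subalgebra $\g_r=\mathfrak{so}_{2r+1}$ with vertices $0,\dots,r-1$. We
write $V_r(\xi)$ for the irreducible $\g_r$-module attached to a
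partition $\xi$.

\begin{theorem}\label{B}
As $\Theta$ runs over the indecomposable projective functors up to
parity shift, the operators $[\Theta]$ form a basis of
$(T\otimes T)^{S_n}$. In particular, a projective functor is determined,
up to parity shifts of its summands, by its effect on characters. For
$r\ge n$, the subspace $(T_r\otimes T_r)^{S_n}$ is spanned by the basis
vectors that it contains, and exactly
$$
\sum_{\xi\vdash n}\dim V_r(\xi)_\gamma\,\dim V_r(\xi)_\delta
$$
of these come from functors $\tM_\gamma\to\tM_\delta$.
\end{theorem}

\vspace{2mm}\noindent{\bf Harish-Chandra bimodules.}
Call a two-sided ideal $J$ of $A_\gamma$ {\em admissible} if $A_\gamma/J$
lies in $\tM_\gamma$. Let $\mathcal H_{\delta,\gamma}$ consist of the
$(A_\delta,A_\gamma)$-superbimodules which lie in $\tM_\delta$, are
killed on the right by an admissible ideal, and are sums of rational
modules under the adjoint action of $\gl_n$. Let
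$\mathsf A_{\delta,\gamma}:=\bigoplus_{X,Y}\Hom_\SS(X,Y)$, summing over
the indecomposable 1-morphisms $\gamma\to\delta$ in $\JJ$ up to shift.
This is a locally unital graded superalgebra.

\begin{theorem}\label{Cthm}
The supercategory $\mathcal H_{\delta,\gamma}$ is equivalent to the
supercategory of finite-dimensional right
$\mathsf A_{\delta,\gamma}$-supermodules on which all elements of
sufficiently large degree act as zero. In particular, it has a graded
lift, and its irreducible objects are in bijection with the
indecomposable projective functors $\tM_\gamma\to\tM_\delta$, both up to
parity shift.
\end{theorem}

\vspace{2mm}\noindent{\bf Discussion.}
Categorical actions on category $\O$ for $\q_n$ were developed for
non-integer weights by Brundan and Davidson \cite{BD1,BD2}, using the
isomorphisms of Kang, Kashiwara and Tsuchioka \cite{KKT}. Brundan and
Savage \cite{BS} construct actions of a version of $\UU(\g)$ with extra
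Clifford generators. We need $\UU(\g)$ itself, acting on the larger
category $\tM$, so we verify the inversion relations separately in
section~\ref{inversion}. The idea of killing the weights that do not
occur in tensor space comes from type A, where Mackaay, Sto\v si\'c and
Vaz \cite{MSV} and Webster \cite{W} related such quotients to Soergel
bimodules. The invariant theory in section~\ref{inva} is the same as
that behind the affine oriented Brauer-Clifford supercategory of
\cite{BCK}.

We do not give a Kazhdan-Lusztig type recursion for the basis in
Theorem~\ref{B}. Like the orthodox basis that appears for half-integral
weights in \cite{BD2}, it is defined by decomposing diagrammatic objects
into indecomposables.

\section{Translation functors}\label{trans}

We recall what is needed about $\gl_n$. Take $\mu\in\Z^n$ with
$\mu+\rho$ dominant. Let $\chi$ be its central character, $M_0(\mu)$ the
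Verma module, and $Z_\chi$ the completion of the center at $\chi$, with
maximal ideal $\m$. A {\em BG functor} on $\M^0_\chi$ is a functor
$\theta\prec E\otimes-$ with $E$ rational. For two such functors,
\cite[\S3]{BG} shows that $\Nat(\theta,\theta')$ is a free
$Z_\chi$-module of finite rank, and that evaluation gives
\begin{equation}\label{bg}
\Nat(\theta,\theta')/\m\Nat(\theta,\theta')\cong
\Hom(\theta M_0(\mu),\theta'M_0(\mu)).
\end{equation}
The module $\theta'M_0(\mu)$ is projective in category $\O$ for $\gl_n$.
Hence a morphism that is invertible or surjective on $M_0(\mu)$ is so on
every object. Likewise, an endomorphism that is nilpotent on $M_0(\mu)$
is nilpotent on every object.

The functor $\Res\Ind\cong\bigwedge(\q_{\bar1})\otimes-$ is a BG functor.
So an ideal of the center of $U$ which kills $\Ind M_0(\mu)$ acts
nilpotently on $\Ind Y$ for each $Y\in\M^0_\chi$. Every $X\in\M$ is a
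quotient of $\Ind\Res X$. Thus the center of $U$ acts on $X$ through a
finite-dimensional quotient, and its characters are those of highest
weights in $\Z^n$. By \cite{S1}, two such weights have the same central
character if and only if they have the same image under $\wt$. This
proves (\ref{blocks}).

Since $C_m\otimes C_m^{\operatorname{sop}}\cong\End_\C(C_m)$, every
$C_m$-superbimodule is the tensor product of $C_m$ with its supercentral
part. In particular $\Theta\prec C_{m(\delta)}\otimes\Theta\prec\Theta$
for any superfunctor $\Theta$ with values in $\tM_\delta$. So the
identity is a translation functor, and translation functors are closed
under composition.

\begin{lemma}\label{detect}
If a morphism between translation functors is invertible, surjective, or
a nilpotent endomorphism on every object of category $\O$, then it has
the same property on every object.
\end{lemma}

\begin{proof}
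Compose with $\Res$ on the left, and with $\pr_\gamma\Ind$ or
$C_{m(\gamma)}\otimes\pr_\gamma\Ind$ on the right. This gives a morphism
of BG functors, so the property holds on induced objects. Every object
has a presentation by induced objects, and our functors are exact.
\end{proof}

Let $V$ be the natural $\q$-supermodule and $c$ its odd involution. We
have $\End_\C(V)\cong\q\oplus\q^*$, and the Casimir tensor of the second
summand is an even element $\Omega\in(\End_\C(V)\otimes\q)^\q$ which
anticommutes with $c$. The flips, the maps $c$ and the action of $\Omega$
on $V\otimes X$ generate a natural action of the affine Sergeev
superalgebra on $V^{\otimes d}\otimes X$. Let $\bd_k\in\Z^n$ be the $k$th
unit vector. If $X$ is a Verma supermodule of highest weight $\mu$, then
$V\otimes X$ has a filtration with sections of highest weights
$\mu+\bd_k$, on which
\begin{equation}\label{eig}
\Omega^2\text{ acts as }\mu_k(\mu_k+1);
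\end{equation}
see \cite{HKS,BD1}. This is a polynomial identity in $\mu$, so it also
holds for weights with values in a commutative algebra.

We have $\wt(\mu+\bd_k)=\wt(\mu)+\alpha_j$, where $j\ge0$ is determined by
$j(j+1)=\mu_k(\mu_k+1)$. By Lemma~\ref{detect}, for $X\in\M_\gamma$ the
module $V\otimes X$ is the sum of its components in the blocks
$\gamma+\alpha_j$, and $\Omega^2-j(j+1)$ is nilpotent on the $j$th one.
Let $E_jX$ be the generalized $\sqrt{j(j+1)}$-eigenspace of $\Omega$. For
$j>0$, the $j$th component is $E_jX\oplus\Pi E_jX$. For $j=0$ it is
$E_0X$, and we let $c$ act on it as one more Clifford generator. This
defines translation functors $E_j:\tM_\gamma\to\tM_{\gamma+\alpha_j}$.

Let $R$ denote the quiver Hecke superalgebra of $\g$. The next statement
is \cite[Theorems 3.13 and 5.4]{KKT}. The formulae there involve only one
or two adjacent tensor factors, so they define supernatural
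transformations.

\begin{theorem}[Kang-Kashiwara-Tsuchioka]\label{kkt}
There are supernatural transformations $x:E_j\to E_j$ and
$\tau:E_iE_j\to E_jE_i$ of functors on $\tM$ which satisfy the relations
of $R$ for a suitable choice of parameters, with $x$ nilpotent on each
object. Suppose that $\bj$ is a permutation of $\bi$, with $r$ entries
equal to $0$. Then the maps $E_\bi X\to E_\bj X$ induced by the affine
Sergeev superalgebra form the image of $1_\bj R1_\bi\otimes C_r$, where
$C_r$ is generated by the maps $c$ on the factors $E_0$.
\end{theorem}

Let $F_j$ be the right adjoint of $E_j$ on $\tM$. For $j>0$, it is the
summand of $V^*\otimes-$ adjoint to $E_j$. For $j=0$, the last Clifford
generator and the mate of $c$ are anticommuting odd automorphisms of the
relevant block component of $V^*\otimes X$, and $F_0X$ is one of the two
eigenspaces of their product. In all cases, this block component is
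$F_jX\oplus\Pi F_jX$ as a $\q$-superm" "odule. It follows that, up to
multiplicities and parity shifts, the words in the $E_j$ and $F_j$ are
the pieces of the functors of tensoring with {\em mixed tensors}, that
is, with sums of modules $V^{\otimes a}\otimes(V^*)^{\otimes b}$.

Let $p(\mu)$ be the number of positive entries of $\mu$, and let
$\gamma=\wt(\mu)$. The number of non-zero entries of $\mu$ plus
$m(\gamma)$ equals $2n+2p(\mu)$. So the Verma supermodule
$M(\mu)\in\tO_\gamma$ has character
$$
\ch M(\mu)=2^{n+p(\mu)}e^\mu\prod_{\alpha>0}\frac{1+e^{-\alpha}}{1-e^{-\alpha}}.
$$
For $X\in\tO_\gamma$, write $\ch X=\sum_{\wt(\mu)=\gamma}c_\mu\ch M(\mu)$
and put $[X]:=\sum c_\mu v_\mu$; the sum may be infinite. Multiplying by
$\ch V=2\sum_ke^{\bd_k}$ or its dual, and projecting to a block, we find
\begin{equation}\label{chars}
[E_jX]=e_j[X],\qquad[F_jX]=f_j[X].
\end{equation}
By BGG reciprocity \cite{B}, the class of the projective cover of the
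irreducible of highest weight $\mu$ is a positive multiple of $v_\mu$
plus finitely many higher terms. Hence a projective object of $\tO$ is
determined by its character, up to parity shifts of its summands.

\section{Typical blocks}\label{typ}

Call $\la=(-a_1,\dots,-a_n)$ {\em deep} if $a_1\ge2n$ and
$a_{k+1}-a_k\ge2n$ for all $k$. Given a deep $\la$, we put
$\kappa:=\wt(\la)$ and $M:=M(\la)$, and we let $\chi$ be the central
character of $M_0(\la)$. Note that $m(\kappa)=n$. The weight $\la$ is the
highest one occurring in $\tO_\kappa$, so $M$ is projective and
\begin{equation}\label{dim}
\dim\Hom(M,X)=\text{the coefficient of $v_\la$ in $[X]$}\qquad(X\in\tO_\kappa).
\end{equation}
The following is a version of the typical equivalences of \cite{P,FM}.
We include a proof since we need it for generalized central characters.

\begin{proposition}\label{penkov}
We have $\Id\prec\Ind\pr_\chi\Res$ on $\M_\kappa$. The superalgebra $Z$ of
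endomorphisms of the identity functor of $\tM_\kappa$ is a power series
ring in $n$ even variables. If $\m$ denotes its maximal ideal and
$\Theta:\tM_\kappa\to\tM_\kappa$ is a translation functor, then
$\Nat(\Id,\Theta)$ is a free $Z$-module of finite rank, and evaluation
identifies its reduction modulo $\m$ with $\Hom(M,\Theta M)$.
\end{proposition}

\begin{proof}
Let $I:=\pr_\kappa\Ind:\M^0_\chi\to\M_\kappa$. Its right adjoint is
$G:=\pr_\chi\Res$. Let $\Gamma$ be the multiset of sums of distinct
positive roots. For $\beta\in\Gamma$, the weights $\la\pm\beta$ are
strictly decreasing with negative entries, and the multiset $\rho-\Gamma$
is stable under $S_n$. The restriction of a Verma supermodule of highest
weight $w\la$ therefore has sections $M_0(w\cdot(\la-\beta))$, and only
$\beta=0$ contributes to $G$. By linear independence of Verma characters,
$G$ kills no non-zero object of $\O_\kappa$. So the counit $IG\to\Id$ is
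surjective on $\O_\kappa$, hence everywhere by Lemma~\ref{detect}. Thus
$G$ is faithful.

The module $\Ind M_0(\la)$ has a Verma filtration with highest weights
$\la+\beta$, and only $\beta=0$ contributes to $I$. So $IM_0(\la)$ is
induced from the regular module of the Clifford superalgebra of weight
$\la$. Its endomorphism superalgebra is $C_n$, and with this action it is
$M$. By (\ref{bg}), the superalgebra $\Nat(I,I)=\Nat(\Id,GI)$ is finite
over $Z_\chi$ and reduces to $C_n$. As $C_n$ is separable, this reduction
splits. So $I$ lifts to a functor $\tilde I:\M^0_\chi\to\tM_\kappa$ with
$\tilde IM_0(\la)=M$.

For $X\in\tM_\kappa$, the module $GX$ is a $C_n$-superbimodule. Its
supercentral part $\tilde GX$ defines the right adjoint of $\tilde I$,
and $GX\cong C_n\otimes\tilde GX$. So $\tilde G$ is exact and faithful.
Since $GM$ is a sum of $2^n$ copies of $M_0(\la)$, the unit
$\Id\to\tilde G\tilde I$ is invertible on $M_0(\la)$. It is a morphism of
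BG functors, so it is invertible. Therefore $\tilde I$ is an equivalence.

For $X\in\M_\kappa$ we now have
$X\prec C_n\otimes X\cong I\tilde G(C_n\otimes X)\prec IGX$, naturally in
$X$. The other assertions follow by applying (\ref{bg}) to the BG functor
$\tilde G\Theta\tilde I$.
\end{proof}

\section{Invariant theory}\label{inva}

Put $W:=V^{\otimes d}$. Let $\Omega_k\in(\End_\C(W)\otimes U)^\q$ be
$\Omega$ placed in the $k$th factor. On $W\otimes X$, the $\Omega_k$ are
conjugate to each other by permutations, so they all act as elements of
the affine Sergeev superalgebra.

\begin{lemma}\label{fft}
The space $(\End_\C(W)\otimes U)^\q$ is spanned by the products
$g\,\Omega_1^{p_1}\cdots\Omega_d^{p_d}z$, where $g$ lies in the finite
Sergeev superalgebra and $z$ lies in the supercenter of $U$.
\end{lemma}

\begin{proof}
As a map $\End_\C(V)^*\to\q$, the tensor $\Omega$ is a split surjection of
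$\q$-supermodules. So it makes $S^r(\q)$ a summand of
$(\End_\C(V)^*)^{\otimes r}$. Consequently, every element of
$(\End_\C(W)\otimes S^r(\q))^\q$ is the supertrace over the last $r$
factors of $g'\Omega_{d+1}\cdots\Omega_{d+r}$ for some
$g'\in\End_\q(V^{\otimes(d+r)})$. By Sergeev duality \cite{S2}, we may take
$g'$ to be a permutation times a product of $c$'s. Following the strands
of the permutation, the supertrace is a multiple of
$g\,\Omega_1^{p_1}\cdots\Omega_d^{p_d}$ times a product of elements
$\operatorname{str}(\Omega^pc^e)$, one for each closed loop. The same
expression defines an invariant with coefficients in $U$, of the required
form and with the given symbol. Now use induction on the PBW degree.
\end{proof}

\begin{proposition}\label{full}
For deep $\la$, the map $1_\bj R1_\bi\to\Hom_{\tO}(E_\bi M,E_\bj M)$ is
surjective for all $\bi$ and $\bj$.
\end{proposition}

\begin{proof}
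Take $f\in\End_{U\otimes C_n}(W\otimes M)$. By adjunction and
Proposition~\ref{penkov}, it extends to an endomorphism of the functor
$W\otimes-$ on $\tM_\kappa$. Let $J$ be the annihilator of $M$ in $U$, and
evaluate this endomorphism on $(U/J)\otimes C_n$. By naturality it is a
bimodule map. As the supercenter of $C_n$ is $\C$, it is given by an
element of $(\End_\C(W)\otimes U/J)^\q$, which acts on $W\otimes M$ as $f$.

By Proposition~\ref{penkov} and naturality, $U/J$ is a bimodule summand
of a sum of copies of $(\Ind\C)\otimes U/J$ and its parity shift. Under
the adjoint action it is therefore projective among sums of rational
$\q$-supermodules. So $U\to U/J$ splits, and $f$ comes from
$(\End_\C(W)\otimes U)^\q$. The supercenter of $U$ acts on $M$ by scalars,
by (\ref{dim}). Lemma~\ref{fft} now shows that $f$ comes from the affine
Sergeev superalgebra.

We may assume that $\bj$ is a permutation of $\bi$, since otherwise the
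blocks differ. By Theorem~\ref{kkt}, $1_\bj R1_\bi\otimes C_r$ surjects
onto $\Hom_{U\otimes C_n}(E_\bi M,E_\bj M)$. It remains to take
supercentral parts with respect to $C_r$.
\end{proof}

\section{The inversion relations}\label{inversion}

We use the categorification theorem of Kang, Kashiwara and Oh
\cite{KKO1,KKO2}; see \cite{BK,ELV} for its formulation in terms of
2-supercategories. For a dominant integral weight $\Lambda$, let
$\mathcal R^\Lambda$ be the super Karoubi envelope of the supercategory
with objects $\bi$ and morphism spaces $1_\bj R^\Lambda1_\bi$, where
$R^\Lambda$ is the cyclotomic quotient of $R$. Then $\UU(\g)$ acts on
$\mathcal R^\Lambda$, with $E_j$ adding a strand and with $x$ and $\tau$
acting in the obvious way. The empty sequence has weight $-\Lambda$ and is
killed by all $F_j$. Forgetting degree and parity, the rational
Grothendieck group is the irreducible module of lowest weight $-\Lambda$.
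The same holds for $\g_r$.

\begin{proposition}\label{action}
The functors $E_j$ and $F_j$, with $x$, $\tau$ and the adjunction, define
an action of $\SS$ on the supercategories $\tM_\gamma$.
\end{proposition}

\begin{proof}
Put $\tM_\gamma:=0$ for $\gamma\notin P_n$. Only the inversion relations
remain to be checked. Fix $i$ and $j$, and let $\varrho$ be the morphism
involving $E_iF_j$ which should be invertible. By Lemma~\ref{detect} and
exactness, it suffices to check this on the projective cover of each
irreducible $L\in\tO$.

Let $\mu$ be the highest weight of $L$. Choose a strict partition $\nu$
with $n$ parts such that $\la:=\mu-(\nu_n,\dots,\nu_1)$ is deep and
$a_1>j$. By Sergeev duality, $(V^*)^{\otimes|\nu|}$ has a summand of
highest weight $\la-\mu$. So $(V^*)^{\otimes|\nu|}\otimes L$ has a
composition factor of highest weight $\la$. Hence
$\Hom_U(V^{\otimes|\nu|}\otimes M,L)\ne0$, and so
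$\Hom_{\tO}(E_\bi M,L)\neq0$ for some $\bi$. The projective cover of $L$
is thus a summand of $E_\bi M$, up to parity shift.

Define $\Lambda$ by letting $\langle h_l,\Lambda\rangle$ be $1$ for
$l\in\{a_1-1,\dots,a_n-1\}$ and $0$ otherwise. By (\ref{chars}) and
(\ref{dim}), $\End(E_lM)=\C$ in the first case and $E_lM=0$ in the
second. The dot is nilpotent, so it vanishes on $E_lM$. We obtain a
superfunctor
$$
\Phi:\mathcal R^\Lambda\to\tO,\qquad\bi\mapsto E_\bi M,
$$
which commutes with all $E_l$, $x$ and $\tau$. It is full by
Proposition~\ref{full}.

Let $\phi:\Phi F_j\to F_j\Phi$ be the mate of the equality
$E_j\Phi=\Phi E_j$. We claim that $\phi$ is invertible on each object
$X=\bi$. Since $a_1>j$, we have $f_jv_\la=0$ and
$\langle h_j,\kappa\rangle=\langle h_j,-\Lambda\rangle$. Induction on the
length of $\bi$, using the inversion relations in $\mathcal R^\Lambda$,
gives $[\Phi F_jX]=f_j[\Phi X]=[F_j\Phi X]$. Both objects are projective,
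so they have the same summands up to parity shift. In particular,
$F_j\Phi X$ is a quotient of some $\Phi Y$. By fullness, the map
$$
\Hom(Y,F_jX)=\Hom(E_jY,X)\to\Hom(E_j\Phi Y,\Phi X)=\Hom(\Phi Y,F_j\Phi X)
$$
is surjective, and it sends $g$ to $\phi_X\circ\Phi g$. So $\phi_X$ is
surjective. Comparing characters proves the claim.

Being a mate, $\phi$ is compatible with $\eta$ and $\eps$. The morphism
$\varrho$ is built from these and from $x$ and $\tau$, and the integer $h$
in (\ref{inv}) is the same on both sides of $\Phi$. So $\phi$ identifies
$\Phi(\varrho_X)$ with $\varrho_{\Phi X}$. The former is invertible,
hence so is the latter.
\end{proof}

\section{Natural transformations}

From now on we use the relations derived in \cite{BE}. In particular,
$E_j$ and $F_j$ are biadjoint up to shift \cite[Proposition 6.2]{BE}. Fix
a deep $\la$. Write $H(X,Y):=\Hom_\SS(X,Y)$ and
$S:=H(1_\kappa,1_\kappa)$, and let $S_+$ be the part of $S$ of positive
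degree.

Let $\gamma$ be a weight with no positive coordinate and with coordinate
sum $-n$. The definition of $P_n$ gives the following in $\SS$:
\begin{equation}\label{vanish}
F_01_\gamma=0,\qquad
F_j1_\gamma=0\text{ if }\gamma_j=0,\qquad
E_j1_\gamma=0\text{ if }\gamma_{j+1}=0,
\end{equation}
where $j>0$ in the middle statement. If $\gamma$ is regular with
$\gamma_j=0$ and $\gamma_{j+1}=-1$, then (\ref{inv}) and (\ref{vanish})
show that $E_j1_\gamma$ is an equivalence, with inverse $F_j$ up to shift.
Any two regular weights are joined by such steps. So $\JJ$ is generated by
words passing through any one regular weight.

\begin{lemma}\label{bubbles}
The algebra $S$ is a polynomial ring $\C[y_1,\dots,y_n]$ on generators of
positive degree, and the action identifies its completion with $Z$.
\end{lemma}

\begin{proof}
By \cite[Theorem 8.1]{BE}, $S$ is generated by bubbles of positive degree.
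If $j$ is not of the form $a_k-1$ or $a_k$, then
$\langle h_j,\kappa\rangle=0$ and $E_j1_\kappa=F_j1_\kappa=0$. The
generators of color $j$ are then genuine bubbles, so they vanish.

Let $j=a_k-1$. As $E_j1_\kappa$ is an equivalence, $p\mapsto E_jp$ is an
isomorphism $S\to H(E_j1_\kappa,E_j1_\kappa)$. Let $y_k$ be the preimage
of the dot. Since $\langle h_j,\kappa\rangle=-1$, the bubbles of color $j$
are generated by the genuine bubbles that factor through
$F_jE_j1_\kappa$. These are multiples of powers of $y_k$. At the weight
$\kappa+\alpha_j$, the bubbles of color $a_k$ and positive degree vanish,
as in the previous paragraph. Sliding across $E_j$ by
\cite[Proposition 7.3(iii)]{BE}, we deduce that the bubbles of color $a_k$
at $\kappa$ are also polynomials in $y_k$. So the $y_k$ generate $S$.

Each $y_k$ kills $M$, so its image in $Z$ lies in $\m$. It remains to show
that these images are linearly independent in the $n$-dimensional space
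$\m/\m^2$. Let $D:=\C[t_1,\dots,t_n]/(t_1,\dots,t_n)^2$, and let $M_t$ be
the image under $\tilde I$ of the Verma module over $D$ of highest weight
$\la+t$. Then $\End(M_t)=D$, so we have a homomorphism $Z\to D$ which
kills $\m^2$. By (\ref{eig}), $\Omega^2$ acts on $E_jM_t$ as
$j(j+1)+(2\la_k+1)t_k$. By Theorem~\ref{kkt}, it also acts as a polynomial
in the dot. So $y_k$ maps to a non-zero multiple of $t_k$.
\end{proof}

\begin{lemma}\label{count}
For every 1-morphism $Y:\kappa\to\kappa$ in $\SS$, evaluation at $M$ is an
isomorphism
$H(1_\kappa,Y)/H(1_\kappa,Y)S_+\stackrel{\sim}{\to}\Hom(M,YM)$.
\end{lemma}

\begin{proof}
By the inversion relations, $Y$ is a summand of a sum of shifts of words
$F_\bi E_\bj$. For such a word, surjectivity follows by adjunction from
Proposition~\ref{full}. So the map is always surjective.

Similarly, $Y$ is a summand of a sum of shifts of words $E_\bi F_\bj$. By
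the second adjunction, it is therefore enough to show that
$$
\dim H(F_\bi1_\kappa,F_\bj1_\kappa)/H(F_\bi1_\kappa,F_\bj1_\kappa)S_+
\le\dim\Hom(F_\bi M,F_\bj M)
$$
when $\bj$ is a permutation of $\bi$. If $0$ occurs in $\bi$, then
$F_\bi1_\kappa=0$, since the coordinate sum drops below $-n$. So we may
assume that all colors are positive. Write
$f_\bi v_\la=\sum_\mu c_\bi(\mu)v_\mu$. By (\ref{nat}), (\ref{chars}) and
(\ref{dim}), the right hand side is $\sum_\mu c_\bi(\mu)c_\bj(\mu)$.

By \cite[Theorem 8.1]{BE}, the space on the left is spanned by diagrams
made of downward dots and crossings. These satisfy the relations of the
quiver Hecke algebra of type $\mathrm A_\infty$
\cite[Proposition 3.5]{BE}. We have $F_j1_\kappa=0$ unless $j$ is some
$a_k$. In that case $F_j1_\kappa$ is an equivalence, so its dot lies in
$F_jS_+$. Thus our space is a quotient of $1_\bj R'1_\bi$, where $R'$ is
the cyclotomic quiver Hecke algebra of type $\mathrm A_\infty$ with
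multicharge $(a_n,\dots,a_1)$. The quotient map kills the ideal generated
by the idempotents $1_{\mathbf l}$ with $F_{\mathbf l}1_\kappa=0$.

By \cite[Theorem 5.8]{HM}, $1_\bj R'1_\bi$ has a basis indexed by pairs of
standard tableaux of a common multipartition shape $\nu$, with residue
sequences $\bj$ and $\bi$. Each basis element factors through
$1_{\mathbf l}$, where $\mathbf l$ lists the residues of $\nu$ row by row,
starting with the first component. Suppose that some component of $\nu$
has a second row, and let $a$ be the charge of the first such component.
Then $\mathbf l$ begins with some residues that are all at least $a$,
followed by $a-1$. The earlier letters do not change the coefficient of
$\eps_{a-1}$, which is $0$ in $\kappa$. So $F_{\mathbf l}1_\kappa=0$ by
(\ref{vanish}).

Hence only shapes with at most one row in each component survive. If the
row of charge $a_k$ has length $\nu_k$, then the number of standard
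tableaux with residue sequence $\bi$ is $c_\bi(\la-\sum_k\nu_k\bd_k)$. This
gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
(i) First let $X=1_\kappa$. By \cite[Theorem 8.1]{BE} and
Lemma~\ref{bubbles}, the graded pieces of $H(1_\kappa,Y)$ are
finite-dimensional and vanish in sufficiently negative degrees. By
Lemma~\ref{count} and the graded Nakayama lemma, it is a finitely
generated $S$-module. Its completion maps to the free $Z$-module
$\Nat(\Id,Y)$. This map is an isomorphism modulo $\m$, by
Lemma~\ref{count} and Proposition~\ref{penkov}. So it is an isomorphism.

In general we may assume that $X=A1_\kappa B$ for words $A$ and $B$. The
two adjunctions give $H(X,Y)\cong H(1_\kappa,A'YB')$, up to shift, for
suitable adjoint words $A'$ and $B'$. They give the corresponding
isomorphism for $\Nat$ too, so we are done by the first case. Note that
$BN$ is killed by a power of $\m$ for each object $N$. So all elements of
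$H(X,Y)$ of sufficiently large degree vanish on $N$, and infinite sums act
in the obvious way.

(ii) By Proposition~\ref{penkov}, $1_\kappa$ acts as a projective functor.
Projective functors are stable under composition with translation
functors on both sides. This follows from the tensor identity, because
$\pr_{\chi'}(E\otimes-)$ vanishes on all but finitely many blocks of
$\M^0$. So $\JJ$ acts by projective functors.

Conversely, consider $\Ind(E\otimes\pr_{\chi'}\Res-)$. Translating from
$\chi'$ to the regular character $\chi$ and back gives a non-zero multiple
of the identity functor \cite{BG}. Also, every rational $\gl_n$-module is
a summand of the restriction of a mixed tensor. By the tensor identity,
there are therefore mixed tensors $E'$ and $E''$ such that
$$
\Ind(E\otimes\pr_{\chi'}\Res-)\prec E'\otimes\Ind\pr_\chi\Res(E''\otimes-).
$$
The functor $\Ind\pr_\chi\Res$ takes values in the blocks $\wt(\la+\beta)$
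for $\beta\in\Gamma$, which are regular. It is a summand of
$(\Ind\C)\otimes-$. The module $\Ind\C$ is both projective and injective
among rational supermodules. As $V$ is faithful, it is also a subquotient
of a sum of parity shifts of mixed tensors, so it is a summand of such a
sum. Thus our functor is a summand of a sum of parity shifts of words of
bounded length passing through $\kappa$. Only finitely many of these words
act non-trivially, by adjunction, Proposition~\ref{penkov} and
(\ref{chars}).

Finally, take $X$ in $\JJ$. The graded pieces of $H(X,X)$ are
finite-dimensional and vanish in sufficiently negative degrees. So its
completion is an inverse limit of finite-dimensional graded quotients,
whose radicals are graded. It follows that $\JJ$ is Krull-Schmidt, and
that the even endomorphism ring of an indecomposable remains local after
completion. If two indecomposables become isomorphic after completion,
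then some homogeneous component of the isomorphism is invertible, so they
differ by a shift. Together with (i), this completes the proof.
\end{proof}

\section{The Grothendieck group}

For $r\ge n$, Weyl's decomposition of tensor space \cite[\S10.2]{GW} gives
$$
T_r=\bigoplus_{\xi\vdash n}V_r(\xi)\otimes S^\xi,
$$
where $S^\xi$ is the Specht module. The orthogonal complement of $T_r$ in
$\V_r^{\otimes n}$ involves only modules $V_r(\xi)$ with $|\xi|<n$. Let
$\kappa_0:=-\eps_1-\dots-\eps_n$. Among the $V_r(\xi)$ with $|\xi|\le n$,
those having $\kappa_0$ as a weight are the ones with $|\xi|=n$. Hence
$$
W_r:=(T_r\otimes T_r)^{S_n}\cong\bigoplus_{\xi\vdash n}\End(V_r(\xi))
$$
is the image of the ideal generated by $1_{\kappa_0}$ in the modified
enveloping algebra $\dot U(\g_r)$. This ideal kills $v_\nu$ when some
$|\nu_k|>r$. So $W_r$ is spanned by the operators of words in the colors
$0,\dots,r-1$ which pass through $\kappa_0$.

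\begin{proof}[Proof of Theorem~\ref{B}]
Let $X_1,\dots,X_s$ be indecomposable 1-morphisms in $\JJ$, no two of
which differ by a shift. Up to shift, each is cut out of a word through
$\kappa_0$ by an even idempotent of degree zero. For large $r$, the
finite-dimensional algebra containing this idempotent is a quotient of the
corresponding finite-dimensional algebra for $\UU(\g_r)$. So $X_l$ lifts
to a summand $\hat X_l$ of the same word in the Karoubi envelope of
$\UU(\g_r)$. By \cite[Lemma 11.6, Theorem 11.7]{BE}, the rational
Grothendieck ring of this envelope, with degree and parity forgotten, is a
quotient of $\dot U(\g_r)$. Choose $u_l\in\dot U(\g_r)$ mapping to the
class of $\hat X_l$. By (\ref{chars}), it acts on $\V^{\otimes n}$ as
$[X_l]$.

If $|\xi|<n$, then $\hat X_l$ acts as zero on the cyclotomic
categorification of $V_r(\xi)$, because the weight category at $\kappa_0$
is zero. So $u_l$ kills $V_r(\xi)$. Also $\hat X_l$ kills $M(\nu)$ when
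some $|\nu_k|>r$. It follows that $[X_l]\in W_r$.

Suppose that $\sum_lc_l[X_l]=0$. Then $u:=\sum_lc_lu_l$ kills $V_r(\xi)$
for all $|\xi|\le n$. The quotient of $\dot U(\g_r)$ by the idempotents
$1_\gamma$ with $\gamma\notin P_n$ is finite-dimensional, by the
triangular decomposition. It is semisimple by Weyl's theorem, and its
irreducible modules are exactly these $V_r(\xi)$. So $u$ vanishes in this
quotient, and therefore in the rational Grothendieck ring of $\SS$. Since
$X_l$ has a graded local endomorphism ring, its multiplicity as a summand,
summed over all shifts, defines a linear functional on that ring. Applying
it gives $c_l=0$. This proves linear independence. The operators span
$\bigcup_rW_r=(T\otimes T)^{S_n}$, because each $W_r$ is spanned by
operators of words in $\JJ$.

The matrix entries of any $[\Theta]$ are non-negative. Indeed,
$\Theta M(\nu)$ is a summand of a module that is free over
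$U(\mathfrak n^-)$, where $\mathfrak n^-$ is the negative nilpotent
subalgebra of $\q$. So the coefficient of $v_\mu$ in its class is a
positive multiple of the dimension of the $\mu$-weight space of its
$\mathfrak n^-$-coinvariants. Consequently, if a word has its operator in
$W_r$, then each indecomposable summand has its operator in
$$
(T\otimes T)^{S_n}\cap(\V_r^{\otimes n}\otimes\V_r^{\otimes n})=W_r.
$$
So $W_r$ is spanned by the basis vectors it contains. Taking the dimension
of $1_\delta W_r1_\gamma$ gives the formula.
\end{proof}

\begin{example}\label{rankone}
For $n=1$ we have $T=\V$, so there is exactly one indecomposable
projective functor between any two blocks. On $\tM_0$ it is $E_0F_0$,
which acts on characters as multiplication by $2$. It sends the
irreducible object to its projective cover, so it is not a sum of parity
shifts of the identity. Thus characters do not determine arbitrary
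translation functors.
\end{example}

\section{Harish-Chandra bimodules}

\begin{proof}[Proof of Theorem~\ref{Cthm}]
Write $A:=A_\gamma$. For an admissible ideal $J$, let
$\mathcal H^J\subset\mathcal H_{\delta,\gamma}$ consist of the bimodules
killed by $J$. Its objects have finite length and finite-dimensional
morphism spaces, since this is true of their restrictions to $\gl_n$
\cite{BG}. For a rational $\gl_n$-module $E$ and $B\in\mathcal H^J$, the
bimodule maps
$$
C_{m(\delta)}\otimes\pr_\delta\big((\Ind E)\otimes A/J\big)\to B
$$
correspond to the $\gl_n$-maps $E\to B$ for the adjoint action. So the
bimodules $\Theta(A/J)$, for $\Theta$ a projective functor, are projective
in $\mathcal H^J$ and generate it.

Every object of $\tM_\gamma$ is a module over some admissible $A/J$, and
our functors are right exact. Therefore
$$
\Nat(\Theta,\Theta')=\varprojlim_J\Hom(\Theta(A/J),\Theta'(A/J)).
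$$
The spaces on the right are finite-dimensional, and the transition maps
are surjective by projectivity. So each of them is a quotient of
$\Nat(\Theta,\Theta')$, say by $K_J$. By Morita theory and
Theorem~\ref{A}, $\mathcal H^J$ is equivalent to the supercategory of
finite-dimensional right supermodules over the completion of
$\mathsf A_{\delta,\gamma}$ which are killed by $K_J$. These equivalences
are compatible as $J$ varies.

Now fix $\Theta$ and $\Theta'$. As noted in the proof of Theorem~\ref{A},
each $K_J$ contains the product of all graded pieces of sufficiently large
degree. The $K_J$ form a directed family with intersection zero, inside a
product of finite-dimensional spaces. By linear compactness, for each $N$
some $K_J$ lies in the product of the pieces of degree at least $N$. A
finite-dimensional supermodule involves only finitely many indecomposable
$\Theta$. So it is killed by some $K_J$ if and only if it is killed by all
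elements of sufficiently large degree. Taking the union over $J$ gives the
equivalence. The finite-dimensional graded supermodules provide the graded
lift, and the description of the irreducible objects follows from
Theorem~\ref{A}(ii).
\end{proof}

\end{document}
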